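\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{plc}{$p$-adic Littlewood Conjecture}
\newtheorem*{bbek}{Theorem BBEK}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}

\title{A counting proof of the complexity bound for counterexamples\\
to the $p$-adic Littlewood conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime and let $\alpha$ be a real number with
$\inf_{q\ge1}q\cdot\|q\alpha\|\cdot|q|_p>0$. Badziahin, Bugeaud, Einsiedler
and Kleinbock deduced from measure rigidity that the number of blocks of
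length $n$ in the continued fraction of $\alpha$ is subexponential in $n$.
We prove this by counting $2\times2$ integer matrices, with no ergodic theory.
The argument gives the bound $\exp(Cn(\log\log n)^2/\log n)$. It also reproves
the theorem of Einsiedler and Kleinbock that these numbers $\alpha$ form a set
of Hausdorff dimension zero.
\end{abstract}

\section{Introduction}

Write $\|x\|$ for the distance from a real number $x$ to $\Z$. Littlewood
asked whether $q\cdot\|q\alpha\|\cdot\|q\beta\|$ takes arbitrarily small
values on the positive integers, whatever the real numbers $\alpha$ and
$\beta$. De Mathan and Teuli\'e \cite{MT} replaced the last factor by the
$p$-adic absolute value of $q$, and were led to the following problem.

\begin{plc}
If $p$ is prime and $\alpha$ is real, then
\begin{equation}\label{plc}
\inf_{q\ge1}\,q\cdot\|q\alpha\|\cdot|q|_p=0 .
\end{equation}
\end{plc}

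Both questions are open. In both, the exceptions form a set of Hausdorff
dimension zero, by theorems of Einsiedler, Katok and Lindenstrauss \cite{EKL}
and of Einsiedler and Kleinbock \cite{EK}, respectively.

A number $\alpha=[a_0;a_1,a_2,\ldots]$ violating \eqref{plc} is irrational and
has bounded partial quotients. Its \emph{complexity} $p(n,\alpha)$ is the
number of different words among $a_{s+1}\ldots a_{s+n}$, $s\ge0$. Badziahin,
Bugeaud, Einsiedler and Kleinbock obtained the following restriction on it
\cite[Theorem 2.1]{BBEK}.

\begin{bbek}
If $\lim_{n\to\infty}n^{-1}\log p(n,\alpha)>0$, then \eqref{plc} holds for
every prime $p$.
\end{bbek}

Their proof depends on the classification of invariant measures of positive
entropy due to Lindenstrauss \cite{L} and to Einsiedler and Lindenstrauss
\cite{EL15}. Aka and Gonen Cohen \cite{AG} have recently recovered
Theorem BBEK from a stronger equidistribution theorem, which again uses
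\cite{L}.

The aim of this note is to prove Theorem BBEK from first principles. We need
only the basic properties of convergents, reduced bases of plane lattices, and
the pigeonhole principle. Section 2 contains the statements and a comparison
with earlier methods, and Section 3 contains the proof. Section 4, which is
independent of it, treats the lower bound for the complexity that accompanies
Theorem BBEK in \cite{BBEK}.

\section{Results on the $p$-adic Littlewood conjecture}

\subsection{High complexity case}

For a prime $p$ and $0<\eps\le1/2$, put
\[
E=E(p,\eps)=\{\alpha\in\R:\ q\cdot\|q\alpha\|\cdot|q|_p\ge\eps
\text{ for all }q\ge1\}.
\]
Let $W(n)$ be the number of words of length $n$ that occur in the sequence
$a_1a_2\ldots$ of at least one element of $E$.

\begin{theorem}\label{main}
There is a constant $C$, depending only on $p$ and $\eps$, such that
\[
W(n)\le\exp\Bigl(Cn\,\frac{(\log\log n)^2}{\log n}\Bigr),\qquad n\ge3 .
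\]
\end{theorem}

If $\alpha$ violates \eqref{plc}, then it lies in some $E(p,\eps)$, and
$p(n,\alpha)\le W(n)$. Thus Theorem \ref{main} implies Theorem BBEK. Since the
bound is uniform over $E$, it also yields Theorem 1.1 of \cite{EK}.

\begin{corollary}\label{dim}
The set $E\cap[0,1]$ has box dimension zero. Hence the numbers violating
\eqref{plc} form a set of Hausdorff dimension zero.
\end{corollary}

The proofs in \cite{EK,BBEK} give no rate, and we know of no earlier one.
Lower bounds for the size of the exceptional set, should it be non-empty, are
given by Badziahin, Pavlenkov and Zorin \cite{BPZ}.

\subsection{Low complexity case}

An infinite word is \emph{recurrent} if each of its finite blocks appears in
it infinitely many times. Apart from the value of the constant, the next two
statements come from \cite[Theorem 2.3, its proof, and Corollary 2.4]{BBEK}.

\begin{theorem}\label{low}
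Let $\alpha=[a_0;a_1,a_2,\ldots]$ and suppose that $a_{m+1}a_{m+2}\ldots$ is
recurrent for some $m\ge0$. Let $q_m$ be the denominator of
$[a_0;a_1,\ldots,a_m]$. Then every integer $\ell\ge1$ has a positive multiple
$Q$ with $Q\cdot\|Q\alpha\|\le2q_m^2$.
\end{theorem}

The choice $\ell=p^n$ gives \eqref{plc}. More generally, let
$\mathcal D=(d_k)_{k\ge1}$ be a sequence of integers $d_k\ge2$, and let
$1/|q|_{\mathcal D}$ be the largest product $d_1\cdots d_n$, $n\ge0$, that
divides $q$. The choice $\ell=d_1\cdots d_n$ gives \eqref{plc} with
$|q|_{\mathcal D}$ in place of $|q|_p$.

\begin{corollary}\label{lowcor}
If $\inf_{q\ge1}q\cdot\|q\alpha\|\cdot|q|_{\mathcal D}>0$ for some
$\mathcal D$, then $p(n,\alpha)-n$ tends to infinity.
\end{corollary}

\subsection{Comparison with earlier methods}

The proof of Theorem \ref{main} looks at the residues $b/a$, modulo a fixed
power of $p$, of the good rational approximations to $p^k\alpha$ whose
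denominators lie in a given range. The set of these residues is non-empty and
omits $0$, so no translation by a unit preserves it. As a result, these sets
determine the digits of a $p$-adic integer attached to a reduced lattice basis.
For a suitable length of the range, the sets seldom change when the range is
moved along, so there are few possible sequences of such $p$-adic integers.
Finally, two of these integers almost determine the stretch of continued
fraction between them.

The closest earlier argument is that of Einsiedler and Lindenstrauss
\cite{EL23}, who classify measures of positive entropy for forms of $\SL_2^k$.
They use arithmeticity to transfer entropy from one direction to another, even
after conditioning on the leafwise measures, and they deduce invariance under a
unipotent group. Our proof is a finite, contrapositive counterpart of that
scheme, with sets of residues in place of leafwise measures. In this
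correspondence, the last assertion of Lemma \ref{sets} stands for the product
structure of \cite{EKa,L}, and Lemma \ref{shift} stands for the passage from
entropy to translation invariance, an idea going back to Rudolph \cite{R}.
Lemma \ref{few} uses a device familiar from Bourgain and Lindenstrauss
\cite{BL}: integer matrices of small height that nearly commute must commute.
No result of these papers is used below.

\section{High complexity case}

In this section, implied constants depend only on $p$ and $\eps$. We write
$|\cdot|$ for the Euclidean norm of a vector and for the operator norm of a
matrix. A $2\times2$ matrix of determinant $\pm1$ has the same norm as its
inverse. Fix a power $P=p^h$ with $P>6/\eps^2$.

\subsection{Auxiliary results}

Let $\alpha\in E$ have convergents $p_t/q_t$, with $p_{-1}=1$ and $q_{-1}=0$.
For integers $t,k\ge0$, put
\[
g_{t,k}=\begin{pmatrix}q_t^{-1}&0\\0&q_t\end{pmatrix}
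\begin{pmatrix}1&0\\-\alpha&1\end{pmatrix}D^k,
\qquad D=\diag(p^{1/2},p^{-1/2}).
\]
If $(x,y)$ is the image under $g_{t,k}$ of an integer vector $(a,b)$ with
$a\ne0$, then the definition of $E$, applied to $q=|a|p^k$, gives
\begin{equation}\label{prod}
|xy|=|a|\cdot|b-ap^k\alpha|\ge\eps .
\end{equation}
We also have $\eps\le q_t\|q_t\alpha\|<q_t/q_{t+1}$, so that
\begin{equation}\label{flow}
g_{s,k}\,g_{t,k}^{-1}=\diag(q_t/q_s,\,q_s/q_t)
\quad\text{has norm at most }\eps^{-|s-t|}.
\end{equation}

Call $(t,k)$ a \emph{cell} if $k\ge h$ and $t>pk$. For a cell we have
$q_t\ge2^{(t-1)/2}\ge p^{k/2}$. Using this when $a=0$, and \eqref{prod} when
$a\neq0$, we get
\begin{equation}\label{short}
|z|\ge\sqrt\eps\quad\text{for all non-zero }z\in g_{t,k}\Z^2 .
\end{equation}
By Lagrange--Gauss reduction, a plane lattice of covolume $1$ has a basis whose
two lengths have product at most $2/\sqrt3$. For every $\alpha\in E$ and every
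cell we may therefore fix
\[
\gamma_{t,k}=\begin{pmatrix}*&*\\ b_1&b_2\end{pmatrix}\in\SL_2(\Z)
\]
such that both columns of $B_{t,k}=g_{t,k}\gamma_{t,k}$ have length at most
$2/\sqrt\eps$. In particular, $|B_{t,k}|^2\le8/\eps$. After exchanging the
columns and changing the sign of one of them if necessary, we have
$p\nmid b_2$. Set
\[
v_{t,k}=b_1/b_2\in\Z_p .
\]

For $0<\eta\le1$, let $S_\eta(t,k)\subset\Z/P\Z$ be the set of residues $b/a$,
where $(a,b)$ runs through the integer vectors with $p\nmid a$ whose image
$z=(x,y)$ under $g_{t,k}$ satisfies
\begin{equation}\label{region}
|xy|+\eta|z|^2\le6/\eps .
\end{equation}

\begin{lemma}\label{sets}
The set $S_\eta(t,k)$ is non-empty and does not contain $0$. If $(s,k)$ and
$(t,k)$ are cells and $0<\eta'\le\eps^{2|s-t|}\eta$, then
$S_\eta(t,k)\subset S_{\eta'}(s,k)$.
\end{lemma}

\begin{proof}
One column $(a,b)$ of $\gamma_{t,k}$ has $p\nmid a$, and its image satisfies
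\eqref{region} because $2|xy|\le|z|^2\le4/\eps$. If $a\ne0$ and $P\mid b$,
then \eqref{prod}, used with $k-h$, gives
\[
|xy|=P\,|a|\cdot|b/P-ap^{k-h}\alpha|\ge P\eps>6/\eps,
\]
so the residue $0$ does not occur. Finally, the matrix \eqref{flow} preserves
$xy$ and multiplies $|z|^2$ by at most $\eps^{-2|s-t|}$.
\end{proof}

The next lemma shows that these sets detect the first $p$-adic digit at which
two of the numbers $v_{t,k}$ differ.

\begin{lemma}\label{shift}
Let $g,\gamma,B,v$ be attached to $\alpha\in E$ and a cell $(t,k)$, and let
$g',\gamma',B',v'$ be attached to $\alpha'\in E$ and a cell $(t',k)$. Write
$S$ and $S'$ for the sets of residues of $\alpha$ and $\alpha'$. Suppose that
\[
\gamma\equiv\gamma'\pmod P,\qquad |B-B'|\le\eps\eta/20,\qquad |v-v'|_p=p^{-d},
\]
where $0<\eta\le1$ and $d\le k-h$. Then
$S_\eta(t,k-d)\ne S'_{\eta/2}(t',k-d)$.
\end{lemma}

\begin{proof}
Put $A=B'B^{-1}$ and $\delta=\gamma'\gamma^{-1}$. Then $Ag=g'\delta$ and
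$|A-I|\le(\eps\eta/20)\sqrt{8/\eps}\le\eta/10$. Moreover,
$\delta\equiv I\pmod P$ and $\delta_{21}=b_2b_2'(v'-v)$. Hence
\[
\tilde\delta=D^d\delta D^{-d}
=\begin{pmatrix}\delta_{11}&p^d\delta_{12}\\
p^{-d}\delta_{21}&\delta_{22}\end{pmatrix}
\equiv\begin{pmatrix}1&0\\c&1\end{pmatrix}\pmod P
\]
is an integer matrix, with $p\nmid c$, and $A\,gD^{-d}=g'D^{-d}\,\tilde\delta$.

Let $(a,b)$ give an element of $S_\eta(t,k-d)$, and let $z=(x,y)$ be its image
under $gD^{-d}$. The matrix $\tilde\delta$ sends $(a,b)$ to a vector congruent
to $(a,b+ca)$ modulo $P$, whose image under $g'D^{-d}$ is $z'=(x',y')=Az$.
Since $|z'-z|\le\eta|z|/10$, we have
\[
|x'y'|+\frac\eta2|z'|^2
\le|xy|+\Bigl(\frac1{10}+\frac1{200}+\frac{121}{200}\Bigr)\eta|z|^2\le\frac6\eps .
\]
Thus $S_\eta(t,k-d)+c\subset S'_{\eta/2}(t',k-d)$. If the two sets of the
statement were equal, they would be invariant under translation by $c$, which
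generates $\Z/P\Z$. They would then be empty or contain $0$, contrary to
Lemma \ref{sets}.
\end{proof}

The last lemma says that $v_{t,k}$ and $v_{t+n,k}$ nearly determine the change
of basis between the two cells.

\begin{lemma}\label{few}
There is an even integer $\kappa=\kappa(p,\eps)>0$ with the following
property. Let $n\ge2$, $K=\kappa n$ and $w,w'\in\Z$. As $\alpha$ ranges over
$E$ and $(t,k)$ over the cells with
\[
k\ge K+h,\qquad v_{t,k}\equiv w,\qquad v_{t+n,k}\equiv w'\pmod{p^K},
\]
the matrix $T=\gamma_{t,k}^{-1}\gamma_{t+n,k}$ takes $O(n)$ values.
\end{lemma}

\begin{proof}
We may assume that there is such a triple $(\alpha,t,k)$. Let $T_0$ be its
matrix, and let $\mathcal F\subset\SL_2(\Z)$ be the set of all the quotients
$TT_0^{-1}$. From $T=B_{t,k}^{-1}\,g_{t,k}\,g_{t+n,k}^{-1}\,B_{t+n,k}$ and
\eqref{flow}, the elements of $\mathcal F$ have norm at most
$H=64\eps^{-2n-2}$. The second row of $\gamma_{t,k}T=\gamma_{t+n,k}$ shows
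that the row vector $(w,1)T$ is a unit multiple of $(w',1)$ modulo $p^K$. So
$(w,1)$ is a left eigenvector, modulo $p^K$, of every element of $\mathcal F$.

We claim that, if $\kappa$ is large enough, then for integer matrices $U$
\begin{equation}\label{zero}
|U|\le2H^2\ \text{ and }\ (w,1)U\equiv0\pmod{p^{K/2}}
\quad\Longrightarrow\quad U=0 .
\end{equation}
Indeed, let $e$ be a non-zero column of $U$, and put $(a,b)=\gamma_{t,k}e$ for
our chosen triple. The congruence says that $p^{K/2}\mid b$. Now $B_{t,k}e$ is
$p^{K/4}$ times the image of $(a,b/p^{K/2})$ under $g_{t,k-K/2}$. By
\eqref{short} we get $|e|\gg p^{\kappa n/4}$. For large $\kappa$ this
contradicts $|e|\le2H^2$, whatever $n$.

Applying \eqref{zero} to $U=\delta\delta'-\delta'\delta$, we see that any two
elements $\delta,\delta'$ of $\mathcal F$ commute. Next, if
$\delta\in\mathcal F$ has trace $\pm2$, then $U=\delta\mp I$ satisfies
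$U^2=0$. Its eigenvalue on $(w,1)$ has square $0$ modulo $p^K$, and so is
divisible by $p^{K/2}$. By \eqref{zero}, $\delta=\pm I$.

Hence either $\mathcal F\subset\{\pm I\}$, or $\mathcal F$ lies in the
centralizer in $\SL_2(\Z)$ of a matrix with distinct eigenvalues. In a
suitable complex basis, this centralizer is a group of matrices
$\diag(\xi,\xi^{-1})$ with $\xi+\xi^{-1}\in\Z$. At most $8$ of them have
$1/2\le|\xi|\le2$, as this forces $|\xi+\xi^{-1}|<3$. Taking quotients, we see
that at most $8$ have $\xi$ in any given annulus $R\le|\xi|\le2R$. Since
$H^{-1}\le|\xi|\le H$ on $\mathcal F$, this set has $O(\log H)=O(n)$ elements.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $J\ge2$ be an integer and put $N=J^{J+1}$. We shall prove that
\begin{equation}\label{goal}
W(N)\le\exp\bigl(O(J^J\log J)\bigr)=\exp\Bigl(O\Bigl(N\,\frac{\log J}{J}\Bigr)\Bigr).
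\end{equation}
For each word counted by $W(N)$, fix $\alpha\in E$ and $s\ge0$ such that the
word is $a_{s+1}\ldots a_{s+N}$. We attach a code to the word, and we bound
both the number of codes and the number of words with a given code.

\medskip\noindent\emph{Step 1: choice of a scale.}
Put $L=\kappa J^J$, $s_0=s+p(h+L)$ and $\eta_j=\eps^{4J^j}$. Consider the
rectangle of cells
\[
s_0<t\le s_0+N,\qquad h<k\le h+L .
\]
At each cell, at most $P$ of the inclusions
$S_{\eta_0}\subset S_{\eta_1}\subset\dots\subset S_{\eta_J}$ are strict. We
can therefore fix $j$, with $0\le j<J$, for which the proportion of cells of
the rectangle with $S_{\eta_j}\ne S_{\eta_{j+1}}$ is at most $P/J$. Call these
cells \emph{unstable} and the others \emph{stable}.

Put $n=J^{j+1}$, $K=\kappa n$ and $r=N/n$. Since $n\mid N$ and $K\mid L$, the
rectangle is a disjoint union of grids of the form
\[
\{(t_i,k-d):\ 1\le i\le r,\ 0\le d<K\},\qquad t_i=t_1+(i-1)n,\quad k\ge K+h .
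\]
Each grid has $rK=\kappa N$ cells, so one of them has at most
$u=\kappa PJ^J$ unstable cells. Fix such a grid, and label its cells by the
pairs $(i,d)$.

As $\eta_{j+1}\le\eps^{2n}\eta_j$, Lemma \ref{sets} shows that $S_{\eta_j}$ at
either of the cells $(i-1,d)$, $(i,d)$ is contained in $S_{\eta_{j+1}}$ at the
other. Consequently,
\begin{equation}\label{run}
\text{if $(i-1,d)$ and $(i,d)$ are both stable, they have the same set }S_{\eta_j}.
\end{equation}

\medskip\noindent\emph{Step 2: the code.}
The code of the word consists of:
\begin{itemize}
\item[(a)] the integers $j$ and $k$, and the set of unstable labels $(i,d)$;
\item[(b)] for each unstable $(i,d)$, the digit of $p^d$ in the $p$-adic
expansion of $v_{t_i,k}$;
\item[(c)] for each stable $(i,d)$ such that $i=1$ or $(i-1,d)$ is unstable,
the set $S_{\eta_j}(t_i,k-d)$;
\item[(d)] for each $i$, the matrix $\gamma_{t_i,k}$ modulo $P$, and the
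entries of $B_{t_i,k}$ rounded down to multiples of $\eps\eta_j/40$.
\end{itemize}
The number of possibilities for (a) is at most
\[
JL\sum_{l\le u}\binom{\kappa N}{l}\le JL\cdot J^u(1+1/J)^{\kappa N}
=\exp\bigl(O(J^J\log J)\bigr).
\]
Given (a), there are at most $p^u$ possibilities for (b), at most $2^{P(K+u)}$
for (c), and $\exp(O(rJ^j))$ for (d). Each of $u$, $K$ and $rJ^j$ is $O(J^J)$.
So there are at most $\exp(O(J^J\log J))$ codes.

\medskip\noindent\emph{Step 3: the code determines every $v_{t_i,k}$ modulo $p^K$.}
Take two words with the same code, and mark the data of the second by primes.
By (c) and \eqref{run}, they have the same set $S_{\eta_j}$ at every stable
label. Suppose that $|v_{t_i,k}-v'_{t'_i,k}|_p=p^{-d}$ for some $i$ and some
$d<K$. The digits of $p^d$ then differ, so $(i,d)$ is stable by (b). Since
$\eta_{j+1}\le\eta_j/2\le\eta_j$, we obtain
\[
S_{\eta_j}(t_i,k-d)=S'_{\eta_j}(t'_i,k-d)=S'_{\eta_j/2}(t'_i,k-d).
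\]
By (d), Lemma \ref{shift} applies with $\eta=\eta_j$ and excludes this
equality.

\medskip\noindent\emph{Step 4: few words share a code.}
Fix a code. By Step 3 and Lemma \ref{few}, each matrix
$\gamma_{t_i,k}^{-1}\gamma_{t_{i+1},k}$ has $O(n)$ possible values. Since
$r\log n=(j+1)J^{J-j}\log J\le J^J\log J$, their product
$\gamma_{t_1,k}^{-1}\gamma_{t_r,k}$ has at most $\exp(O(J^J\log J))$ possible
values.

To return to the word, put
\begin{equation}\label{M}
M_t=\begin{pmatrix}q_{t-1}&q_t\\p_{t-1}&p_t\end{pmatrix},
\qquad\text{so that}\qquad
M_{t+1}=M_t\begin{pmatrix}0&1\\1&a_{t+1}\end{pmatrix}.
\end{equation}
The ratio of the entries in the second column of $M_s^{-1}M_{s+N}$ is
$[0;a_{s+1},\ldots,a_{s+N}]$. As $N$ is given, this matrix determines the
word. It factors as
\[
M_s^{-1}M_{s+N}=X(s,t_1)\cdot\gamma_{t_1,k}^{-1}\gamma_{t_r,k}\cdot X(s+N,t_r)^{-1},
\]
where $X(l,t)$ is the integer matrix
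\[
X(l,t)=M_l^{-1}\diag(p^k,1)\,\gamma_{t,k}
=p^{k/2}\,(g_{l,0}M_l)^{-1}\,(g_{l,0}\,g_{t,0}^{-1})\,B_{t,k}.
\]
The matrix $g_{l,0}M_l$ has determinant $\pm1$ and entries in $[-1,1]$, so
\eqref{flow} gives $|X(l,t)|\ll p^{k/2}\eps^{-|l-t|}$. The numbers $k$,
$|s-t_1|$ and $|s+N-t_r|$ are all $O(J^J)$. Each of the two outer factors
therefore has at most $\exp(O(J^J))$ possible values. Thus at most
$\exp(O(J^J\log J))$ words share a code. Together with Step 2, this proves
\eqref{goal}.

\medskip
Finally, let $n\ge8$ be arbitrary, and let $J$ be the largest integer with
$N=J^{J+1}\le n$. Then $J\gg\log n/\log\log n$ and $\log J\ll\log\log n$.
Covering a word by blocks of length $N$ gives
$W(n)\le W(N)^{\lceil n/N\rceil}$, and the theorem follows from \eqref{goal}.
For $3\le n<8$, the trivial bound $W(n)\le\eps^{-n}$ suffices.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
The numbers in $[0,1]$ with prescribed $a_1,\ldots,a_n$ lie in an interval of
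length at most $2^{1-n}$. By Theorem \ref{main}, $e^{o(n)}$ such intervals
cover $E\cap[0,1]$. The set of exceptions to \eqref{plc} is the union of the
integer translates of the sets $E(p,1/l)\cap[0,1]$, $l\ge2$.
\end{proof}

\section{Low complexity case}

This case was already elementary in \cite{BBEK}. The first proof below is the
pigeonhole argument of that paper, shortened by cancelling a matrix. The second
avoids the structure theorem for words of complexity $n+O(1)$ used there.

\begin{proof}[Proof of Theorem \ref{low}]
For a finite word $V$, let $M(V)$ be the product of the matrices
$\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$ over its successive
letters $a$. By recurrence, $a_{m+1}a_{m+2}\ldots$ has prefixes
$U_1,U_2,\ldots$, each a proper suffix of the next. Choose $i<j$ with
$M(U_i)\equiv M(U_j)\pmod\ell$, and write $U_j=VU_i$. Then $V$ is a non-empty
prefix with $M(V)\equiv I\pmod\ell$. By \eqref{M}, we have
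$M_t\equiv M_m\pmod\ell$ for some $t>m$. Hence $\ell$ divides
\[
Q=|q_mq_{t-1}-q_{m-1}q_t| .
\]
This integer is not zero, because $(q_{m-1},q_m)$ and $(q_{t-1},q_t)$ are
distinct primitive vectors with non-negative entries. It satisfies
$Q\le q_mq_t$ and
$\|Q\alpha\|\le q_m\|q_{t-1}\alpha\|+q_{m-1}\|q_t\alpha\|\le2q_m/q_t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lowcor}]
The number $\alpha$ is irrational with bounded partial quotients. By
Theorem \ref{low}, none of the words $\mathbf a_m=a_{m+1}a_{m+2}\ldots$ is
recurrent, and so none is ultimately periodic. Some block of $\mathbf a_m$ has
a last occurrence, and a prefix of $\mathbf a_m$ that contains this occurrence
cannot appear in $\mathbf a_{m+1}$. Thus, for all large $n$, the word
$\mathbf a_m$ has more blocks of length $n$ than $\mathbf a_{m+1}$. By the
theorem of Morse and Hedlund \cite{MH}, a word that is not ultimately periodic
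has at least $n+1$ blocks of length $n$. For every $m$ we conclude that
$p(n,\alpha)\ge n+1+m$ once $n$ is large enough.
\end{proof}

\end{document}
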